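\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[a4paper,margin=2.8cm]{geometry}
\usepackage{hyperref}

\newcommand{\C}{\mathbf{C}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\Q}{\mathbf{Q}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\Aut}{\mathsf{Aut}}
\newcommand{\hF}{h_{\mathrm F}}
\newcommand{\e}{\varepsilon}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\td}{td}
\DeclareMathOperator{\Pic}{Pic}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{pro}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{mthm}{Theorem}
\renewcommand{\themthm}{\Alph{mthm}}
\newtheorem*{mcor}{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title[Stiffness and non-stiffness on projective surfaces]{Stiffness and non-stiffness on real and complex projective surfaces}
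\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider a random walk with a finite logarithmic moment on a non-elementary group of automorphisms of a compact K\"ahler surface. We show that an ergodic stationary measure which is neither invariant nor carried by an invariant curve must contract volume, at a rate at least equal to its Furstenberg entropy. This extends the stiffness theorems of Cantat--Dujardin and Roda. We then show that stiffness fails if either the invariant volume or the moment condition is dropped. In particular, we construct real rational surfaces with a non-elementary group of automorphisms that preserves no probability measure, which answers a question of Cantat and Dujardin.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

\subsection{Random dynamical systems}
Let $X$ be a compact K\"ahler surface, $\nu$ a probability measure on $\Aut(X)$, and $\Gamma_\nu$ the group generated by its support. A probability measure $\mu$ on $X$ is \textbf{stationary} if $\int f_*\mu\,d\nu(f)=\mu$. Such measures govern the distribution of random orbits. Following Furstenberg, one calls $(X,\nu)$ \textbf{stiff} when all of them are $\Gamma_\nu$-invariant.

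We are concerned with \textbf{non-elementary} groups, whose image in $\mathrm{GL}(H^2(X;\Z))$ contains a non-abelian free group. The standard integrability assumption is
\begin{equation}\tag{M}\label{M}
\int\log L(f)\,d\nu(f)<\infty,\qquad\text{where } L(f)=\max\big(\|f\|_{C^1},\|f^{-1}\|_{C^1}\big)
\end{equation}
and $\|f\|_{C^1}=\max_x\|D_xf\|$. Under \eqref{M}, an ergodic stationary measure has two Lyapunov exponents $\lambda^+\ge\lambda^-$. It is \textbf{hyperbolic} if $\lambda^+>0>\lambda^-$.

A non-elementary group may act on an invariant rational curve by M\"obius maps with no invariant measure. So the real issue is whether stationary measures which are \textbf{Zariski diffuse}, that is, give no mass to proper algebraic subsets, must be invariant.

\subsection{A family of cubic surfaces}\label{ss:example}
Here is the example that will give a negative answer. Put $F(x,y)=xy(x+y)$ and $G(z,w)=zw(z+w)$. Let $Q_1,Q_2$ be binary quadratic forms whose six coefficients are algebraically independent over $\Q$, and consider the cubic surface
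\begin{equation}\label{eq:S}
S=\big\{F(x,y)+z\,Q_1(x,y)+w\,Q_2(x,y)+G(z,w)=0\big\}\subset\PP^3 .
\end{equation}
The line $z=w=0$ meets $S$ in three points $a_1,a_2,a_3$, and the line $x=y=0$ in three points $b_1,b_2,b_3$. The planes through each line cut out a pencil of cubic curves, and translations along these curves are birational maps of $S$. Because \eqref{eq:S} has no term of degree one in $(x,y)$, suitable translations along each pencil fix the base points of the other. They therefore become automorphisms of the blow-up $X_S$ of $S$ at the six points. The translations along each pencil preserve a meromorphic $2$-form, but we shall see that no probability measure is preserved by both families.

\subsection{Stiffness}
For non-elementary subgroups of $\mathrm{SL}_2(\Z)$ acting on $\R^2/\Z^2$, stiffness is due to Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} and to Benoist and Quint \cite{BQ}, under moment assumptions. Frisch and Vigdorovich \cite{FV} recently removed these assumptions. Brown and Rodriguez Hertz \cite{BRH} proved that a hyperbolic stationary measure for area-preserving diffeomorphisms of a real surface is invariant, provided that its stable directions depend on the random itinerary.

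Cantat and Dujardin \cite{CD1} showed that this proviso is essentially automatic for non-elementary groups of automorphisms (Theorem~\ref{thm:CD} below). Their main theorem follows: \emph{if $X$ is a real projective surface, $\nu$ is a finitely supported symmetric measure on its real automorphisms, and $\Gamma_\nu$ preserves an area form on $X(\R)$, then an ergodic stationary measure on $X(\R)$ is invariant or supported on a proper invariant subvariety.}

On the complex surface, the strongest result we know of is due to Roda \cite{Ro} and rests on the factorization method of Brown, Eskin, Filip and Rodriguez Hertz \cite{BEFRH}: \emph{if $\nu$ is finitely supported and $\Gamma_\nu$ is non-elementary with no invariant curve, then a hyperbolic ergodic stationary measure with $\lambda^++\lambda^-\ge0$ is invariant.}

An invariant volume can be missing only if $X$ is rational. Cantat and Dujardin proved stiffness on $X(\R)$ for some of Blanc's groups, whose invariant area is infinite. They observed that all known non-elementary groups preserve a probability measure, and asked whether there is one that does not \cite[\S1.5]{CD3}.

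\subsection{Main results}
\subsubsection{Stiffness}
The \textbf{Furstenberg entropy} of a stationary measure is
\[
\hF(\mu)=\int D(f_*\mu\,|\,\mu)\,d\nu(f),
\]
where $D$ denotes relative entropy. It vanishes exactly when $\mu$ is $\Gamma_\nu$-invariant.

\begin{mthm}\label{A}
Let $X$ be a compact K\"ahler surface and let $\nu$ be a probability measure on $\Aut(X)$ satisfying \eqref{M}, with $\Gamma_\nu$ non-elementary. Let $\mu$ be an ergodic stationary measure which is not supported on a $\Gamma_\nu$-invariant curve. Then either $\mu$ is invariant, or
\[
0<\hF(\mu)\le-2(\lambda^++\lambda^-).
\]
\end{mthm}

The right-hand side is the mean rate at which volume is contracted. It is also the value of $\hF(\mu)$ given by Baxendale's formula for absolutely continuous measures \cite{Ba}.

\begin{mcor}
Let $X$ and $\nu$ be as in Theorem~\ref{A}.
\begin{enumerate}[\rm(1)]
\item Suppose that $\Gamma_\nu$ preserves a continuous volume form, of finite or infinite mass, on a non-empty invariant Zariski open set. Then every ergodic stationary measure on $X$ is invariant or supported on an invariant curve.
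\item The same holds for ergodic stationary measures on an invariant totally real surface on which $\Gamma_\nu$ preserves an area form.
\end{enumerate}
\end{mcor}

Assertion (1) applies to every non-rational surface, and to the groups of Coble and Blanc (see \cite[\S3]{CD1}). In particular, a non-elementary group with no invariant curve on a complex K3 or Enriques surface acts stiffly for every $\nu$ that generates it and satisfies \eqref{M}. For elementary groups we have nothing to add to \cite[\S10.3]{CD1}.

\subsubsection{Non-stiffness}
One would like to remove the two remaining hypotheses, the invariant volume and the moment condition. Neither can be removed.

\begin{mthm}\label{B}
The rational surface $X=X_S$ of \S\ref{ss:example} carries a finitely generated non-elementary group $\Gamma\subset\Aut(X)$ such that
\begin{enumerate}[\rm(1)]
\item $\Gamma$ has no finite orbit and no invariant curve;
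\item $\Gamma$ preserves no probability measure on $X$.
\end{enumerate}
If $Q_1$ and $Q_2$ are real, then $X$ and $\Gamma$ are defined over $\R$ and $X(\R)\neq\emptyset$. In that case, for every $\nu$ with $\Gamma_\nu=\Gamma$, stationary measures on $X(\R)$ exist, and all of them are Zariski diffuse and non-invariant.
\end{mthm}

This answers the question of \cite{CD3}. Taking $\nu$ symmetric and finitely supported, it shows that the main theorem of \cite{CD1} is false without the area form.

A \textbf{Wehler surface} is a smooth surface of degree $(2,2,2)$ in $\PP^1\times\PP^1\times\PP^1$. It is a K3 surface, so its automorphisms preserve a volume form. If it is very general, its automorphism group is non-elementary and has no invariant curve.

\begin{mthm}\label{C}
Let $X$ be a very general complex Wehler surface. There is a symmetric probability measure $\nu$ of finite entropy, with $\Gamma_\nu=\Aut(X)$, which admits a Zariski diffuse ergodic stationary measure that is not invariant.
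\end{mthm}

So the theorem of Frisch and Vigdorovich for tori does not extend to K3 surfaces.

\subsection{Some ingredients of the proofs}
Theorem~\ref{A} uses the theorem of Cantat and Dujardin on stable directions, but neither \cite{BRH} nor \cite{BEFRH}. We replace them by an elementary inequality. Pull back a fine partition of $X$ by two independent random words. The resulting cells are thin ellipsoids in two different directions, so submodularity bounds their entropy from below in terms of round partitions at two other scales. An average over all scales then bounds $\hF(\mu)$. Estimating $\hF$ by comparing scales goes back to Ledrappier \cite{Le} and Crauel \cite{Cr}. This use of submodularity is familiar in projection theory, and appears for instance in the multislicing estimates of B\'enard and He \cite{BH}.

For Theorem~\ref{B}, finite orbits are excluded by counting transcendence degrees. By the classification in \cite{CD2}, any other invariant measure would have an analytic density. This leads to a separation of variables that is incompatible with \eqref{eq:S}. Lesieutre's tri-Coble surfaces \cite{Les}, suggested as candidates in \cite{CD3}, are also six-point blow-ups of cubic surfaces, but their automorphisms come from Bertini involutions.

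For Theorem~\ref{C}, we find a point $p$ such that any finite part of its orbit can be sent close to $p$. We then build $\nu$ by the method of records of \cite{FHTV,EK}. Frisch and Vigdorovich announce in \cite{FV} a general non-stiffness criterion of this kind, with homogeneous and affine examples. We include a proof of the case we need; the new ingredient is the existence of $p$.

\subsection{Organization of the article}
Section~\ref{s:entropy} contains the entropy inequality, and Section~\ref{s:stiff} deduces Theorem~\ref{A} and its corollary. Section~\ref{s:parabolic} recalls what we need about parabolic automorphisms. Theorems~\ref{B} and~\ref{C} are proved in Sections~\ref{s:rational} and~\ref{s:wehler}, which do not depend on Sections~\ref{s:entropy} and~\ref{s:stiff}.

\subsection{Further comments}
\begin{enumerate}[--]
\item Our method gives invariance only. Unlike \cite{BRH,Ro}, it does not describe the conditional measures along stable and unstable manifolds.
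\item We do not determine how far \eqref{M} can be weakened, and we prove Theorem~\ref{C} only on the complex surface.
\end{enumerate}

\subsection{Conventions}\label{ss:conv}
For $\omega=(f_n)_{n\ge0}\in\Aut(X)^\N$ we write $f^n_\omega=f_{n-1}\circ\cdots\circ f_0$. We use the following fact several times: an ergodic stationary measure which is not Zariski diffuse is either uniform on a finite orbit or supported on an invariant curve. Its proof in \cite[\S8.3]{CD1} is a maximum principle and needs no moment condition.

\section{Furstenberg entropy across scales}\label{s:entropy}

In this section $\nu$ satisfies \eqref{M} and $\mu$ is an ergodic stationary measure. The group $\Gamma_\nu$ may be elementary. The letter $C$ denotes constants that depend only on $X$ and its metric.

\subsection{Oseledets directions}
Let $\sigma_n^+(\omega,x)\ge\sigma_n^-(\omega,x)$ be the singular values of the complex linear map $D_xf^n_\omega$. Then $\frac1n\log\sigma_n^\pm\to\lambda^\pm$ almost surely and in $L^1(\nu^\N\times\mu)$. If $\lambda^-<\lambda^+$, the vectors with exponent $\lambda^-$ span an equivariant complex line $E^-(\omega,x)\subset T_xX$. It is \textbf{non-random} if, for $\mu$-almost every $x$, it is almost surely independent of $\omega$. Otherwise we say that it \textbf{depends on the itinerary}.

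For two itineraries $\omega,\omega'$, put
\[
m_n(\omega,\omega',x)=\min_{v\in T_xX,\ |v|=1}\ \max\big(|D_xf^n_\omega v|,\,|D_xf^n_{\omega'}v|\big).
\]

\begin{lem}\label{lem:transverse}
Assume that $\lambda^-<\lambda^+$ and that $E^-$ depends on the itinerary. Then $\liminf_n\frac1n\log m_n\ge\lambda^+$ almost surely for $\nu^\N\times\nu^\N\times\mu$.
\end{lem}

\begin{proof}
Let $\alpha(x)$ be the largest mass of an atom of the law of $E^-(\cdot,x)$. Fix a typical $x$ and a line $\ell\subset T_xX$. By equivariance, the conditional probability of $\{E^-(\omega,x)=\ell\}$ given $f_0,\dots,f_{n-1}$ is at most $\alpha(f^n_\omega x)$. By martingale convergence, it tends to $1$ almost surely on this event. So if $\alpha>0$ on a set of positive measure, then $\alpha(f^n_\omega x)\to1$ with positive probability. The ergodic theorem then gives $\int\alpha\,d\mu=1$, which means that $E^-$ is non-random. Hence $\alpha=0$ almost everywhere, and $E^-(\omega,x)\ne E^-(\omega',x)$ almost surely.

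Let $\ell_n$ and $\ell'_n$ be the complex lines least expanded by $D_xf^n_\omega$ and $D_xf^n_{\omega'}$. For a unit vector $v$ we have $|D_xf^n_\omega v|\ge\sigma_n^+\sin\angle(v,\ell_n)$. Taking $v\in E^-(\omega,x)$ shows that $\ell_n\to E^-(\omega,x)$, and likewise $\ell'_n\to E^-(\omega',x)$. Taking $v$ arbitrary gives
\[
m_n\ge\tfrac12\min\big(\sigma_n^+(\omega,x),\sigma_n^+(\omega',x)\big)\,\sin\angle(\ell_n,\ell'_n).
\]
The last factor has a positive limit, and the lemma follows.
\end{proof}

\subsection{Partitions}
For each integer $k\ge0$, let $\cP_k$ be a Borel partition of $X$ into the Voronoi cells of a maximal $e^{-k}$-separated set. Its atoms have diameter at most $2e^{-k}$, and a set of diameter $\rho$ meets at most $C(1+e^k\rho)^4$ of them. Write $H$ for entropy with respect to $\mu$, and $\cA(x)$ for the atom of a finite partition $\cA$ containing $x$. Then
\begin{equation}\label{eq:count}
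H(\cP_k\,|\,\cA)\le C+4\int\log^+\big(e^k\diam\cA(x)\big)\,d\mu(x).
\end{equation}
In particular $H_k:=H(\cP_k)$ satisfies $0\le H_k\le4k+C$ and $|H_{k+1}-H_k|\le C$. We fix a cluster value $d\in[0,4]$ of $H_k/k$, and we set
\[
H_{k,n}=\int H\big((f^n_\omega)^{-1}\cP_k\big)\,d\nu^\N(\omega).
\]

\begin{lem}\label{lem:scales}
For every $n\ge1$, $\liminf_{k\to\infty}(H_k-H_{k,n})\ge n\,\hF(\mu)$.
\end{lem}

\begin{proof}
Let $x$ have law $\mu$ and be independent of $\omega$. Put $g=f^n_\omega$ and $x_n=g(x)$, so that $x_n$ has law $\mu$. The mutual information $I_n=I(f_0,\dots,f_{n-1}\,;x_n)$ equals $\EE\,D(g_*\mu\,|\,\mu)$. Since $f_{n-1}$ is a bijection independent of $(f_0,\dots,f_{n-2},x)$, the chain rule gives
\[
I_n=I(f_{n-1};x_n)+I(f_0,\dots,f_{n-2}\,;x_n\,|\,f_{n-1})=\hF(\mu)+I_{n-1}.
\]
Thus $I_n=n\,\hF(\mu)$. On the other hand, stationarity gives $H_k-H_{k,n}=\EE\,D_k(g)$, where
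\[
D_k(g)=\sum_{P\in\cP_k}g_*\mu(P)\log\frac{g_*\mu(P)}{\mu(P)}\ \ge0 .
\]
Recall that $D(g_*\mu\,|\,\mu)$ is the supremum of $\int u\,d(g_*\mu)-\log\int e^u\,d\mu$ over continuous functions $u$. The number $D_k(g)$ is the same supremum over $\cP_k$-measurable functions. A continuous function is a uniform limit of $\cP_k$-measurable ones, so $\liminf_kD_k(g)\ge D(g_*\mu\,|\,\mu)$. Fatou's lemma concludes the proof.
\end{proof}

\subsection{The entropy inequality}

\begin{thm}\label{thm:ineq}
Let $\nu$ satisfy \eqref{M} and let $\mu$ be an ergodic stationary measure.
\begin{enumerate}[\rm(1)]
\item One has $\hF(\mu)\le2\max(0,-\lambda^+)+2\max(0,-\lambda^-)$.
\item If $\lambda^-<\lambda^+$ and $E^-$ depends on the itinerary, then $\hF(\mu)\le-\frac d2(\lambda^++\lambda^-)$.
\end{enumerate}
\end{thm}

Assertion (1) refines the invariance principle of \cite{Le,Cr}. It is proved in \cite{BRH2} when $\nu$ is discrete with finite entropy. The point of (2) is that the positive exponent enters with a favourable sign.

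\begin{proof}
Fix $n$, and put $g=f^n_\omega$ and $\cA_k=g^{-1}\cP_k$. For all $k$ and $x$,
\begin{equation}\label{eq:crude}
\diam\cA_k(x)\le2L(g)e^{-k}.
\end{equation}
Since $g$ is $C^1$, for $k$ large enough (depending on $g$) and for all $x$ we also have
\begin{equation}\label{eq:ellipsoid}
\cA_k(x)\subset\exp_x\big\{v\in T_xX\ ;\ |D_xg\,v|\le3e^{-k}\big\}.
\end{equation}
By \eqref{eq:count}, \eqref{eq:crude} and \eqref{M}, each conditional entropy below is bounded, uniformly in $k$, by an integrable function of the itineraries. So upper bounds for $\limsup_k$ may be integrated.

\smallskip
\textbf{Step 1.--} \emph{Proof of} (1). The set on the right of \eqref{eq:ellipsoid} is covered by $C(1+1/\sigma_n^+)^2(1+1/\sigma_n^-)^2$ balls of radius $e^{-k}$. Since $H_k-H(\cA_k)\le H(\cP_k\,|\,\cA_k)$, Lemma~\ref{lem:scales} gives
\[
n\,\hF(\mu)\le C+2\,\EE\log^+(1/\sigma_n^+)+2\,\EE\log^+(1/\sigma_n^-).
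\]
Divide by $n$ and let $n\to\infty$.

\smallskip
\textbf{Step 2.--} \emph{Two independent words.} Let $\omega'$ be an independent copy of $\omega$ and put $\cA'_k=(f^n_{\omega'})^{-1}\cP_k$. Let $a=\lfloor n\lambda^+\rfloor$, $b=\lfloor n\lambda^-\rfloor$, and $k\ge|a|+|b|$. We have
\begin{align*}
H_{k+a}&\le H(\cA_k\vee\cA'_k\vee\cP_{k+b})+H(\cP_{k+a}\,|\,\cA_k\vee\cA'_k),\\
H(\cA_k\vee\cA'_k\vee\cP_{k+b})+H_{k+b}&\le H(\cA_k\vee\cP_{k+b})+H(\cA'_k\vee\cP_{k+b}),
\end{align*}
the second line being the submodularity of entropy. Adding the two lines gives
\begin{multline}\label{eq:submod}
H_{k+a}+H_{k+b}-H(\cA_k)-H(\cA'_k)\\
\le H(\cP_{k+a}\,|\,\cA_k\vee\cA'_k)+H(\cP_{k+b}\,|\,\cA_k)+H(\cP_{k+b}\,|\,\cA'_k).
\end{multline}
For large $k$, \eqref{eq:ellipsoid} shows that
\[
\diam\cA_k(x)\le6e^{-k}/\sigma_n^-\qquad\text{and}\qquad\diam(\cA_k\vee\cA'_k)(x)\le6e^{-k}/m_n.
\]
We apply \eqref{eq:count} to the right-hand side of \eqref{eq:submod} and integrate, to obtain
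\begin{equation}\label{eq:error}
\limsup_{k\to\infty}\big(H_{k+a}+H_{k+b}-2H_{k,n}\big)\le\e_n:=C+4\,\EE\log^+\frac{e^a}{m_n}+8\,\EE\log^+\frac{e^b}{\sigma_n^-}.
\end{equation}
After division by $n$, both integrands tend to $0$ almost surely; for the first one this is Lemma~\ref{lem:transverse}. Since $m_n\ge\sigma_n^-\ge L(f^n_\omega)^{-1}$, they are then bounded by $|\lambda^+|+|\lambda^-|+\frac1n\sum_{i<n}\log L(f_i)$, which is uniformly integrable by \eqref{M}. Hence $\e_n=o(n)$.

\smallskip
\textbf{Step 3.--} \emph{Averaging over scales.} Lemma~\ref{lem:scales} and \eqref{eq:error} give
\[
\liminf_{k\to\infty}\big(2H_k-H_{k+a}-H_{k+b}\big)\ge2n\,\hF(\mu)-\e_n .
\]
The sequence $(H_k)$ has bounded increments. So for fixed $n$, as $K\to\infty$,
\[
\sum_{k=|a|+|b|}^{K}\big(2H_k-H_{k+a}-H_{k+b}\big)=-(a+b)H_K+O(1).
\]
Divide by $K$ and let $K\to\infty$ along a sequence for which $H_K/K\to d$. This gives $2n\,\hF(\mu)-\e_n\le-(a+b)d$. Dividing by $2n$ and letting $n\to\infty$ proves (2).
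\end{proof}

\section{Stiffness}\label{s:stiff}

The non-elementary assumption enters only through the following result.

\begin{thm}[{Cantat and Dujardin \cite[Theorem 9.1]{CD1}}]\label{thm:CD}
Let $X$ be a compact K\"ahler surface and let $\nu$ satisfy \eqref{M}, with $\Gamma_\nu$ non-elementary. Let $\mu$ be an ergodic hyperbolic stationary measure which is not supported on an invariant curve. If $E^-$ is non-random, then $\mu$ is invariant.
\end{thm}

\begin{proof}[Proof of Theorem~\ref{A}]
Assume that $\mu$ is not invariant, so that $\hF(\mu)>0$. If $\lambda^+\le0$, the required bound is Theorem~\ref{thm:ineq}(1). If $\lambda^+>0$, that assertion forces $\lambda^-<0$, so $\mu$ is hyperbolic. By Theorem~\ref{thm:CD}, $E^-$ depends on the itinerary. Theorem~\ref{thm:ineq}(2) now gives $0<\hF(\mu)\le-\frac d2(\lambda^++\lambda^-)$. Thus $\lambda^++\lambda^-<0$, and we conclude because $d\le4$.
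\end{proof}

\begin{proof}[Proof of the Corollary]
By \S\ref{ss:conv} we may assume that $\mu$ is Zariski diffuse. By Theorem~\ref{A} it suffices to show that
\[
\lambda^++\lambda^-=\iint\log|\det\nolimits_\C D_xf|\,d\mu(x)\,d\nu(f)
\]
vanishes. In both cases there is a measurable invariant norm on the line $\Lambda^2_\C T_xX$, defined $\mu$-almost everywhere. In case (1) it comes from the volume form. In case (2) it comes from the area form, because $T_xX$ is the complexification of the tangent plane to the totally real surface. So $\log|\det_\C D_xf|=u(f(x))-u(x)$ for a finite measurable function $u$. The Birkhoff averages $\frac1n(u(f^n_\omega x)-u(x))$ converge almost surely to $\lambda^++\lambda^-$. They also converge to $0$ in probability, since $f^n_\omega x$ has law $\mu$.
\end{proof}

\section{Parabolic automorphisms}\label{s:parabolic}

The group $\Aut(X)$ acts by isometries on the hyperbolic space defined by the intersection form on $H^{1,1}(X;\R)$. An automorphism is \textbf{parabolic} if this isometry is. A group containing two parabolic elements with distinct fixed points at infinity is non-elementary (see \cite[\S2]{CD1}).

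\subsection{Twisting}
Let $f$ be a parabolic automorphism acting by translations on the smooth fibers of a genus $1$ fibration $\pi\colon X\to\PP^1$. Over a small disk $\Delta$ of regular values we can write
\begin{equation}\label{eq:chart}
\pi^{-1}(\Delta)=(\Delta\times\C)/(\Z+\tau(s)\Z),\qquad f(s,\zeta)=(s,\zeta+\theta(s)),
\end{equation}
with $\tau$ and $\theta$ holomorphic. Write $\theta=\beta_1+\beta_2\tau$, where $\beta=(\beta_1,\beta_2)\colon\Delta\to\R^2$ is real analytic. Then $d\beta_1+\tau\,d\beta_2=(\theta'-\beta_2\tau')\,ds$.

\begin{pro}[{see \cite{Ca} and \cite[\S3]{CD2}}]\label{pro:twist}
On a dense open subset of $\Delta$ one has $\theta'-\beta_2\tau'\ne0$, so that $\beta$ is a local diffeomorphism there. In particular, $f$ is minimal on a dense set of fibers.
\end{pro}

\subsection{Invariant measures}

\begin{thm}[{Cantat and Dujardin \cite[Theorem A]{CD2}}]\label{thm:classif}
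Let $\Gamma\subset\Aut(X)$ be a non-elementary group containing a parabolic element, and let $\mu$ be a Zariski diffuse, ergodic, $\Gamma$-invariant probability measure. There is a proper invariant algebraic subset $Z$ such that
\begin{enumerate}[\rm(a)]
\item either $\mu$ is absolutely continuous, with a real analytic density on $X\setminus Z$;
\item or $\mu$ is absolutely continuous with respect to area on an invariant, totally real, real analytic surface $\Sigma\subset X\setminus Z$, with a real analytic density on the regular part of $\Sigma$.
\end{enumerate}
\end{thm}

\section{A rational surface without invariant measures}\label{s:rational}

We keep the notation of \S\ref{ss:example} and write $X=X_S$. The surface $S$ is smooth, because smoothness is a Zariski open condition defined over $\Q$ which holds for $Q_1=Q_2=0$. The points $a_i$ and $b_j$ have rational coordinates. For a polynomial $P$, let $\td(P)$ be the transcendence degree over $\Q$ of the field generated by its coefficients.

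\subsection{The two fibrations}
Let $Y_A$ be the blow-up of $S$ at the $a_i$, and $Y_B$ its blow-up at the $b_j$. The maps $\pi_A=[z:w]$ on $Y_A$ and $\pi_B=[x:y]$ on $Y_B$ are elliptic fibrations. Their fibers are the plane sections in the two pencils, and the exceptional curves are sections. The fibers are anticanonical, so both fibrations are relatively minimal. Consequently, translation by a difference of sections is an automorphism. On the smooth part of an irreducible fiber $C$, it acts as translation by the corresponding element of $\Pic^0(C)$. We define
\begin{itemize}
\item $T_A\subset\Aut(Y_A)$, generated by the translations by $a_2-a_1$ and $a_3-a_1$;
\item $T_B\subset\Aut(Y_B)$, generated by the translations by $2(b_2-b_1)$ and $2(b_3-b_1)$.
\end{itemize}
Setting $(z,w)=u(z_0,w_0)$, the fiber of $\pi_A$ over $[z_0:w_0]$ is the plane cubic
\begin{equation}\label{eq:fibA}
F(x,y)+u\,Q(x,y)+c\,u^3=0,\qquad Q=z_0Q_1+w_0Q_2,\quad c=G(z_0,w_0).
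\end{equation}
Setting $(x,y)=v(x_0,y_0)$, the fiber of $\pi_B$ over $[x_0:y_0]$ is
\begin{equation}\label{eq:fibB}
G(z,w)+v^2\ell(z,w)+F(x_0,y_0)\,v^3=0,\qquad\ell=Q_1(x_0,y_0)\,z+Q_2(x_0,y_0)\,w .
\end{equation}
We identify $b_j$ with a rational vector $(z_j,w_j)$ and put $Q^{(j)}=z_jQ_1+w_jQ_2$. For $j\ne k$, the six coefficients of $Q^{(j)}$ and $Q^{(k)}$ are algebraically independent.

\begin{lem}\label{lem:A}
Every fiber $C$ of $\pi_A$ is reduced and irreducible, and $a_2-a_1$, $a_3-a_1$ generate an infinite subgroup of $\Pic^0(C)$. The fiber through $b_j$ has a node at $b_j$, with tangent cone $Q^{(j)}(x,y)=0$.
\end{lem}

\begin{proof}
If $c=0$ in \eqref{eq:fibA}, we may take $Q=Q^{(j)}$ for some $j$, so $\td(Q)=3$. Then $Q$ is squarefree and prime to $F$. Hence $C$ is irreducible, with a node at $[0:0:1]=b_j$.

If $c\ne0$, rescale $(z_0,w_0)$ so that $c=1$. The pair $(Q_1,Q_2)$ is determined by $Q$, by $Q_1$, and by the point $(z_0,w_0)$ of the curve $G=1$. Thus $6\le\td(Q)+3+1$, that is, $\td(Q)\ge2$. Suppose that $C$ contains a line. This line passes through some $a_i$. After a rational change of coordinates permuting $x$, $y$ and $-x-y$, it is $x=\alpha u$. The identity $\alpha y(\alpha+y)+Q(\alpha,y)+1=0$ then gives $\alpha\neq0$ and $Q=-\alpha^{-2}x^2-\alpha xy-\alpha y^2$, contradicting $\td(Q)\ge2$. So $C$ is reduced and irreducible.

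Now let $c\in\{0,1\}$ and suppose that $a_2-a_1$ and $a_3-a_1$ are torsion. Then $(C,a_1,a_2,a_3)$ has a model over an algebraically closed field $K\subset\C$ of transcendence degree at most $1$: take the algebraic closure of $\Q(j(C))$ if $C$ is smooth, and $\overline\Q$ otherwise. Embed this model in $\PP^2_K$ by $|a_1+a_2+a_3|$, so that the $a_i$ have the same coordinates as in \eqref{eq:fibA}. In the chart $u=1$ it has an equation $P\in K[x,y]$ with cubic part $F$. The two plane models differ by a projective transformation that fixes the line $u=0$ pointwise. Therefore
\[
F(x,y)+Q(x,y)+c=\gamma^{-3}P(\gamma x+\alpha,\gamma y+\beta)
\]
for some $\alpha,\beta\in\C$ and $\gamma\in\C^*$. The left-hand side has no linear term, so $(\alpha,\beta)$ is a critical point of $P$. There are finitely many critical points, because $F_x$ and $F_y$ have no common zero in $\PP^1$. Hence $\alpha,\beta\in K$, and both $\gamma Q$ and $\gamma^3c$ are defined over $K$. This gives $\td(Q)\le1$ if $c=1$, and $\td(Q)\le2$ if $c=0$. Both are contradictions.
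\end{proof}

\begin{lem}\label{lem:B}
\leavevmode
\begin{enumerate}[\rm(1)]
\item The fiber of $\pi_B$ through $a_i$ is smooth, and $T_B$ fixes it pointwise.
\item In \eqref{eq:fibB}, assume that $F(x_0,y_0)=1$. Assume also that either $\td(\ell)=2$, or $\td(\ell)=1$ and $\ell(b_j)=0$ for some $j$. Then the fiber is smooth and contains no finite orbit of $T_B$.
\end{enumerate}
\end{lem}

\begin{proof}
(1) Here $F(x_0,y_0)=0$ and we may take $(x_0,y_0)$ rational, so $\ell$ is prime to $G$. The equation $v^2\ell=-G$ is a smooth Weierstrass equation. Its origin is $a_i$, and its points of order $2$ are the $b_j$. Thus $2(b_j-b_1)=0$ on this fiber.

(2) Let $V$ be the space of all linear forms in the first case, and the line of forms vanishing at $b_j$ in the second. Then $\ell$ is a generic point of $V$ over $\Q$. For $l\in V$ put $D_l=\{G+v^2l+v^3=0\}$. The set $V^\circ$ where $D_l$ is smooth is Zariski open, defined over $\Q$, and contains $0$. So it is connected and contains $\ell$.

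The tangent line to $D_l$ at $b_k$ is $\{(z,w)\in\C b_k\}$, on which the equation becomes $v^2(l+v)=0$. So $b_k$ is a flex if and only if $l(b_k)=0$. In other words, the class $\delta_k=3b_k-(b_1+b_2+b_3)\in\Pic^0(D_l)$ vanishes if and only if $l(b_k)=0$.

Suppose that $T_B$ has a finite orbit on $D_\ell$. Then there is $N\ge1$ such that $N\delta_k=0$ on $D_\ell$ for $k=1,2,3$. Since $\ell$ is generic, this holds over all of $V^\circ$. The $N$-torsion points of the Jacobians form an unramified cover of $V^\circ$, and $\delta_k$ vanishes at $l=0$. Hence $\delta_k$ vanishes identically. So $\ell(b_k)=0$ for all $k$, and $\ell=0$, which is absurd.
\end{proof}

Assertion (2) applies in particular to every $(x_0,y_0)\in\overline\Q^2$ with $F(x_0,y_0)=1$.

\subsection{The group}
By Lemma~\ref{lem:A}, $b_j$ is the only singular point of its fiber, so $T_A$ fixes it. By Lemma~\ref{lem:B}, $T_B$ fixes each $a_i$. Both groups therefore lift to $X$, and we set
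\[
\Gamma=\langle T_A,T_B\rangle\subset\Aut(X).
\]
The two lemmas also provide elements $f\in T_A$ and $g\in T_B$ of infinite order.

The map $f^*$ fixes the isotropic class of the fibers of $\pi_A$, so it is parabolic or of finite order. In the second case a power of $f$ would preserve the exceptional curve over $a_1$, which is the only curve in its class. That curve is a section of $\pi_A$, so this power would be the identity. Thus $f$ is parabolic, and so is $g$. Their fibrations are distinct, so $\Gamma$ is non-elementary.

\begin{pro}\label{pro:noalg}
The group $\Gamma$ has no invariant curve and no finite orbit.
\end{pro}

\begin{proof}
Each of $T_A$ and $T_B$ acts without finite orbits on infinitely many fibers of its fibration. So a component of an invariant curve must be contracted by both $\pi_A$ and $\pi_B$. The irreducible curves of $X$ contracted by $\pi_A$ are the exceptional curves $E_j$ over the $b_j$ and the strict transforms of the irreducible cubics \eqref{eq:fibA}. The $E_j$ are sections of $\pi_B$. The cubics are not contracted by $\pi_B$, since they are not contained in a line. So there is no invariant curve.

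Suppose that $p\in X$ has a finite orbit. By Lemma~\ref{lem:A}, its image in $Y_A$ is a singular point of a fiber. We show that Lemma~\ref{lem:B}(2) applies to the fiber of $\pi_B$ through $p$, which is a contradiction.

\smallskip
\textbf{Case 1.--} \emph{The point $p$ lies on $E_j$.} The group $T_A$ acts on the normalization of the nodal fiber by multiplication by the elements $\zeta$ of an infinite subgroup of $\C^*$. So it acts on the two branches at $b_j$ with multipliers $\zeta$ and $\zeta^{-1}$. Its only finite orbits in $E_j$ are therefore the two tangent directions of the node.

Hence $\pi_B(p)=[x_0:y_0]$ is a root of $Q^{(j)}$, and we can normalize $F(x_0,y_0)=1$. Then $\ell(b_j)=Q^{(j)}(x_0,y_0)=0$. The numbers $x_0,y_0$ are algebraic over the field of coefficients of $Q^{(j)}$. So for $k\neq j$, the number $\ell(b_k)=Q^{(k)}(x_0,y_0)$ is transcendental, and $\td(\ell)=1$.

\smallskip
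\textbf{Case 2.--} \emph{The point $p=[x_0:y_0:z_0:w_0]$ is singular on a fiber \eqref{eq:fibA} with $c\ne0$.} At $(x_0,y_0)$ we have $F+Q+c=0$ and $\nabla F+\nabla Q=0$. Euler's identity gives $3F+2Q=0$, so $F(x_0,y_0)=2c\ne0$. Rescale the coordinates of $p$ so that $F(x_0,y_0)=1$. Then
\[
G(z_0,w_0)=\tfrac12,\qquad\ell(z_0,w_0)=Q(x_0,y_0)=-\tfrac32 .
\]
The curve $G=\frac12$ contains no line, so $z_0$ and $w_0$ are algebraic over the field of coefficients of $\ell$. Let $K$ be the field generated by these coefficients and by $x_0,y_0,z_0,w_0$. Its transcendence degree is at most $\td(\ell)+1$.

The gradient of $z_0Q_1+w_0Q_2$ at $(x_0,y_0)$ and the value $Q_1(x_0,y_0)$ are defined over $K$. Since $w_0\ne0$, these are three independent linear conditions over $K$ on the six coefficients of $(Q_1,Q_2)$. Thus $6\le\td(\ell)+1+3$, that is, $\td(\ell)=2$.
\end{proof}

\subsection{Invariant measures}
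Let $\Omega_A$ and $\Omega_B$ be the meromorphic $2$-forms on $S$ with no zeros and with simple poles along $z=0$ and $x=0$ respectively. We normalize them so that
\[
\Omega_A=R\,\Omega_B,\qquad R=x/z .
\]
Put $s=w/z$ and $t=y/x$. These are local coordinates at a general point of $X$. Away from finitely many fibers, $\Omega_A$ is the product of $ds$ and a holomorphic $1$-form along the fibers of $\pi_A$. So $f^*\Omega_A=\Omega_A$, and likewise $g^*\Omega_B=\Omega_B$.

\begin{lem}\label{lem:sep}
There is no non-empty open subset of $X$ on which $R=\varphi(s)\psi(t)$ with $\varphi$ and $\psi$ holomorphic.
\end{lem}

\begin{proof}
Suppose there is one, and shrink it to a bidisk in $(s,t)$ on which $R\neq0$. Put $\chi(s)=s(1+s)/\varphi(s)^2$. Dividing \eqref{eq:S} by $z^3\varphi^2$ gives
\begin{equation}\label{eq:sep}
\varphi(s)\,\psi(t)^3F(1,t)+\psi(t)^2\big(Q_1(1,t)+s\,Q_2(1,t)\big)+\chi(s)=0 .
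\end{equation}
Differentiating twice in $s$, we get $\varphi''\psi^3F(1,t)+\chi''=0$. If $\varphi''\equiv0$, then $\varphi$ and $\chi$ are affine, which is incompatible with $\varphi^2\chi=s(1+s)$. Otherwise $\psi^3F(1,t)$ is constant. Then \eqref{eq:sep} shows that $\psi^2Q_1(1,t)$ and $\psi^2Q_2(1,t)$ are constant. This is impossible, since $Q_1$ and $Q_2$ are linearly independent.
\end{proof}

\begin{pro}\label{pro:nomeasure}
The group $\Gamma$ preserves no probability measure on $X$.
\end{pro}

\begin{proof}
Otherwise it preserves an ergodic one, $\mu$. By Proposition~\ref{pro:noalg}, $\mu$ is Zariski diffuse, and Theorem~\ref{thm:classif} applies with $Z=\emptyset$. We contradict Lemma~\ref{lem:sep} in both cases of that theorem.

\smallskip
\textbf{Case (a).--} Write $\mu=\rho_A\,\Omega_A\wedge\overline{\Omega_A}=\rho_B\,\Omega_B\wedge\overline{\Omega_B}$. Away from finitely many fibers of $\pi_A$, the function $\rho_A$ is real analytic and $f$-invariant. By Proposition~\ref{pro:twist} it depends only on $s$. Similarly, $\rho_B$ depends only on $t$. Near a general point we have $\log|R|^2=\log\rho_B(t)-\log\rho_A(s)$. Applying the holomorphic derivatives $\partial_s\partial_t$ gives $\partial_s\partial_t\log R=0$. So $R=\varphi(s)\psi(t)$ locally.

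\smallskip
\textbf{Case (b).--} On the regular part of $\Sigma$, where the density is positive, we can write $\mu=|\alpha|$ for a real analytic area form $\alpha$ defined locally up to sign. The complex-valued functions
\[
\rho_A=(\Omega_A|_\Sigma/\alpha)^2\qquad\text{and}\qquad\rho_B=(\Omega_B|_\Sigma/\alpha)^2
\]
are well defined there, off the poles. They are invariant under $f$ and $g$ respectively.

Since $\mu$ is Zariski diffuse, we can choose a small disk $\Sigma_0\subset\Sigma$ in this set, near which $(s,t)$ are coordinates and $\Omega_A$, $\Omega_B$ have no zeros or poles. As $\Sigma_0$ is totally real and analytic, $\rho_A$ and $\rho_B$ extend to non-vanishing holomorphic functions near $\Sigma_0$. The relation $\rho_A=R^2\rho_B$ extends as well.

The periodic points of $f$ lie in a countable union of proper algebraic subsets, so they have measure zero. By Poincar\'e recurrence, almost every $p\in\Sigma_0$ is a limit of points $f^{n_i}(p)\in\Sigma_0\setminus\{p\}$. Both $s$ and $\rho_A$ are constant on this sequence. So some non-zero $v\in T_p\Sigma_0$ satisfies $ds(v)=d\rho_A(v)=0$. These two forms are complex linear on $T_pX$, so $d\rho_A\wedge ds=0$ at $p$.

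The holomorphic form $d\rho_A\wedge ds$ thus vanishes at every point of $\Sigma_0$, hence identically. So $\rho_A$ is locally a function of $s$. Likewise $\rho_B$ is a function of $t$. Taking square roots gives $R=\varphi(s)\psi(t)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{B}]
Assertions (1) and (2) are Propositions~\ref{pro:noalg} and~\ref{pro:nomeasure}. If $Q_1$ and $Q_2$ are real, so are $X$ and the generators of $\Gamma$, because the $a_i$ and $b_j$ are rational points. The set $X(\R)$ is compact, invariant and non-empty, so it carries a stationary measure for every $\nu$ on $\Gamma$. If $\Gamma_\nu=\Gamma$, such a measure is not invariant by (2). Its ergodic components are Zariski diffuse by (1) and \S\ref{ss:conv}.
\end{proof}

\section{Heavy tails on Wehler surfaces}\label{s:wehler}

\subsection{Preliminaries}
Let $X$ be a very general Wehler surface and $\Gamma=\Aut(X)$. We recall some facts from \cite[\S3.1]{CD1}. The three projections to $\PP^1\times\PP^1$ are finite double covers. Their involutions $\iota_1,\iota_2,\iota_3$ generate $\Gamma\simeq\Z/2*\Z/2*\Z/2$. The three projections $\pi_i\colon X\to\PP^1$ are genus $1$ fibrations. Their fiber classes $c_i$ form a basis of the N\'eron--Severi group, with $c_i^2=0$ and $c_i\cdot c_j=2$. The automorphisms $f=\iota_2\iota_3$ and $h=\iota_1\iota_3$ are parabolic, and act by translations on the fibers of $\pi:=\pi_1$ and of $\pi_2$ respectively.

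We need three consequences.
\begin{itemize}
\item All self-intersections are divisible by $4$, so $X$ has no $(-2)$-curve. As a K3 surface has no multiple fibers, the fibers of $\pi$ are reduced and irreducible.
\item The action of $\Gamma$ on the hyperbolic plane of the N\'eron--Severi group is faithful, since its kernel is a finite normal subgroup of a free product. So a non-trivial element fixes at most two boundary points.
\item The group $\Gamma$ has no fixed point in $X$. At such a point, all three partial derivatives of the equation of $X$ would vanish.
\end{itemize}

\subsection{Contracting finite pieces of an orbit}

\begin{lem}\label{lem:spread}
If $U\subset X$ is open and non-empty, then $\pi(h^n(U))=\PP^1$ for all large $n$.
\end{lem}

\begin{proof}
Use the coordinates \eqref{eq:chart} for $h$ and $\pi_2$. By Proposition~\ref{pro:twist}, we may center them at a point of $U$ where $\kappa:=\theta'(0)-\beta_2(0)\tau'(0)\ne0$. For $\xi$ in a compact subset of $\C$ and $n$ large, the point $(\xi/n,0)$ lies in $U$, and
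\[
n\theta(\xi/n)-\lfloor n\beta_1(0)\rfloor-\lfloor n\beta_2(0)\rfloor\,\tau(\xi/n)=\zeta_n+\kappa\xi+O(1/n),
\]
where $(\zeta_n)$ is a bounded sequence of constants. So every subsequence of the maps $\xi\mapsto\pi(h^n(\xi/n,0))$ has a further subsequence converging locally uniformly to a map $\xi\mapsto\pi(0,\zeta+\kappa\xi)$. This limit is a non-constant elliptic function, hence is onto $\PP^1$. If infinitely many of the maps omitted a value, Hurwitz's theorem would give a contradiction at a cluster point of the omitted values.
\end{proof}

\begin{lem}\label{lem:indep}
Let $\gamma_1,\dots,\gamma_r\in\Gamma$ be such that the classes $\gamma_i^*c_1$ are pairwise non-proportional. For $p$ in a residual subset of $X$, the fibers $E_i$ of $\pi$ through $\gamma_i(p)$ are smooth, and $f^{\pm1}\times\cdots\times f^{\pm1}$ is minimal on $E_1\times\cdots\times E_r$ for every choice of signs.
\end{lem}

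\begin{proof}
Let $B\subset\PP^1$ be the set of regular values of $\pi$. Put $\varpi_i=\pi\circ\gamma_i$ and $X^\circ=\bigcap_i\varpi_i^{-1}(B)$. For $s\in B$, view the translation induced by $f$ on $E=\pi^{-1}(s)$ as an element $\beta(s)$ of $H_1(E;\R)/H_1(E;\Z)$. By Kronecker's theorem, minimality fails at $p\in X^\circ$ exactly when
\begin{equation}\label{eq:relation}
\sum_i\big\langle\chi_i,\beta(\varpi_i(p))\big\rangle=0\quad\text{in }\R/\Z
\end{equation}
for some classes $\chi_i\in H^1(E_i;\Z)$ which are not all zero. On a ball in $X^\circ$, we transport the $\chi_i$ flatly and get countably many real analytic equations. It suffices to show that none of them holds identically.

Suppose that one does, with $\chi_1\ne0$. It then persists under analytic continuation along loops in $X^\circ$. Let $N$ be the normal subgroup of the fundamental group of $X^\circ$ generated by the meridians of the singular fibers of $\varpi_1$.

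These fibers are irreducible and are not contained in fibers of $\varpi_i$ for $i\ge2$. So $\varpi_i$ maps $N$ to the trivial subgroup of the fundamental group of $B$. On the other hand, $\varpi_1\colon X^\circ\to B$ is surjective on fundamental groups, since its general fiber is connected. It sends meridians to meridians, since its fibers are reduced. As $\PP^1$ is simply connected, $\varpi_1$ maps $N$ onto the fundamental group of $B$.

Since $H^1(X;\Q)=0$, the global invariant cycle theorem shows that $\chi_1$ is not invariant under monodromy. So some loop in $N$ changes $\chi_1$ into $\chi_1'\neq\chi_1$ and leaves the other $\chi_i$ unchanged. Subtracting the two relations \eqref{eq:relation}, we find that $\langle\chi'_1-\chi_1,\beta\rangle$ vanishes on an open subset of $B$. This contradicts Proposition~\ref{pro:twist}.
\end{proof}

\begin{pro}\label{pro:prox}
There is a point $p\in X$ with the following property. For every finite set $W\subset\Gamma$ and every non-empty open set $U\subset X$, there is $g\in\Gamma$ such that $g(Wp)\cup g^{-1}(Wp)\subset U$.
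\end{pro}

\begin{proof}
Since $\Gamma$ is countable, we can choose $p$ satisfying the conclusion of Lemma~\ref{lem:indep} for all admissible families $(\gamma_i)$ at once.

The classes $e_n=(h^n)^*c_1$ define pairwise distinct boundary points of the hyperbolic plane. A non-trivial element of $\Gamma$ fixes at most two of them. So for large $n$, the points defined by $w^*e_n$, $w\in W$, are distinct. Fix such an $n$ with $\pi(h^nU)=\PP^1$, using Lemma~\ref{lem:spread}. Then fix $m$ with the same two properties, so large that no $w^*e_m$ is proportional to any $w'^*e_n$.

Put $a=h^n$ and $b=h^m$. Lemma~\ref{lem:indep} applies to the family of all $aw$ and $bw$, $w\in W$. Every fiber of $\pi$ meets both $aU$ and $bU$. By minimality there is an integer $j$ such that
\[
f^j(bwp)\in aU\quad\text{and}\quad f^{-j}(awp)\in bU\qquad\text{for all }w\in W.
\]
The element $g=a^{-1}f^jb$ has the required property.
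\end{proof}

\subsection{Proof of Theorem~\ref{C}}
Let $p$ be as in Proposition~\ref{pro:prox}. Put $g_k=\iota_k$ for $k\le3$, and define $g_k$ for $k\ge4$ inductively as follows. Let $W_k$ be the set of products of at most $k$ elements of $\{g_j^{\pm1}\,;\,j<k\}$, including the identity. Put $L_k=\max_{w\in W_k}L(w)$, and choose $g_k$ such that
\begin{equation}\label{eq:gk}
\dist\big(g_k^{\pm1}(wp),p\big)\le2^{-k}/L_k\qquad\text{for all }w\in W_k .
\end{equation}
Set
\[
\nu=\sum_{k\ge1}\frac{q_k}2\big(\delta_{g_k}+\delta_{g_k^{-1}}\big),\qquad q_k=k^{-1/2}-(k+1)^{-1/2}.
\]
This probability measure is symmetric and generates $\Gamma$. It has finite entropy because $q_k\asymp k^{-3/2}$.

Write independent samples of $\nu$ as $f_i=g_{K_i}^{\pm1}$, $i\ge1$, where the $K_i$ are independent with law $(q_k)$. Let $M_n=\max(K_1,\dots,K_n)$. The probability that $M_n<n$ is $(1-n^{-1/2})^n\le e^{-\sqrt n}$. The probability that the first two terms of $(K_i)$ which are at least $k$ both equal $k$ is $(q_k\sqrt k)^2\le k^{-2}$. By the Borel--Cantelli lemma, almost surely and for all large $n$, we have $M_n\ge n$ and the maximum $M_n$ is attained only once.

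Put $y_n=f_1f_2\cdots f_n(p)$. Let $n_1<n_2<\cdots$ be the times at which $M_n$ increases, and let $k_j=M_{n_j}$. For $j$ large and $n_j\le n<n_{j+1}$, both $f_1\cdots f_{n_j-1}$ and $f_{n_j+1}\cdots f_n$ belong to $W_{k_j}$. So \eqref{eq:gk} gives
\[
\dist(y_n,y_{n_j-1})\le2^{-k_j}.
\]
This applies in particular to $n=n_{j+1}-1$. Since $(k_j)$ is strictly increasing, $(y_n)$ converges almost surely to a point $y=y(f_1,f_2,\dots)$.

We have $y(f_1,f_2,\dots)=f_1\big(y(f_2,f_3,\dots)\big)$. So the law $\mu$ of $y$ is stationary, and the conditional law of $y$ given $f_1,\dots,f_n$ is $(f_1\cdots f_n)_*\mu$. If $\mu$ were invariant, $y$ would be independent of the sequence $(f_i)$, hence almost surely constant. Its value would be a fixed point of $\Gamma$, and there is none.

Thus some ergodic component of $\mu$ is not invariant. It is not uniform on a finite orbit, and $\Gamma$ has no invariant curve. By \S\ref{ss:conv} it is Zariski diffuse. \qed

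\end{document}
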